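\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\UH}{\mathbf H}
\newcommand{\Ex}{\mathbf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\ed}{\mathsf e}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{Large-time behavior of finite energy solutions of Hirota's difference equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a nonlinear Fourier transform on $\ell^2(\Z^2)$ which satisfies a Plancherel identity, and use it to show that every positive, finite energy solution of Hirota's difference equation approaches a linear wave after a slowly varying correction of phase. The correction may be omitted for summable data, but not for generic data.
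\end{abstract}

\section{Introduction}

This paper studies positive solutions of Hirota's difference equation
\begin{equation}\label{hirota}
\tau^{13}\tau^{2}=\alpha\,\tau^{12}\tau^{3}+\beta\,\tau^{23}\tau^{1},\qquad \alpha,\beta>0,\quad\alpha+\beta=1 .
\end{equation}
Here $\tau$ is a function on $\Z^3$ and a superscript $j$ denotes a unit shift of the $j$th variable. The equation comes from work of Hirota \cite{Hi} and Miwa \cite{Mi}, and the KP equation, the Toda lattice and many other integrable systems are limits of it. In combinatorics it is known as the octahedron recurrence \cite{Sp}, and it governs the weights in domino shuffling (see \cite{DV}).

Pogrebkov \cite{Po} developed an inverse scattering formalism for (\ref{hirota}), with rapidly decaying data on a coordinate plane. He assumes that the integral equations of the theory are uniquely solvable. Di Francesco and Soto-Garrido \cite{DS} give asymptotics for the linearized equation about special solutions. Much more is known for continuous equations. For the defocusing Davey--Stewartson II equation, the Plancherel identity of Beals and Coifman \cite{BC} was extended to small data in $L^2$ by Brown \cite{Br}, to a weighted Sobolev space by Perry \cite{Pe}, and to all of $L^2$ by Nachman, Regev and Tataru \cite{NRT}, who deduce that all solutions scatter. For KP-II, Hadac, Herr and Koch \cite{HHK} prove scattering for small data. Chen \cite{Ch} recently obtained a Plancherel identity and scattering for a class of large data containing the Schwartz space, along with examples which do not scatter.

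Our main result determines the large-time behavior, in the energy norm, of every positive solution of (\ref{hirota}) with finite energy. There is no condition of smallness or of additional decay. We know of no earlier scattering theorem for (\ref{hirota}), even for small data.

We first write (\ref{hirota}) as an evolution. Put $A=\alpha\tau\tau^{12}/(\tau^1\tau^2)$, $B=\beta\tau\tau^{23}/(\tau^2\tau^3)$ and $D=A+B$, and write a point of $\Z^3$ as $(x_1,x_2,t-x_1)$. Let $T_1,T_2$ be the unit shifts in $x\in\Z^2$ and $\nabla_j=T_j-1$. Then (\ref{hirota}) becomes
\begin{equation}\label{flow}
A_{t+1}=A_t\,\frac{T_2D_t}{D_t},\qquad T_1B_{t+1}=B_t\,\frac{T_2D_t}{D_t}.
\end{equation}
This can be run backwards, since $A_{t+1}+T_1B_{t+1}=T_2D_t$. Our unknown is the real pair $q=(a,b)=(\log(A/\alpha),\log(B/\beta))$. With $d=\log D$ we have
\begin{equation}\label{logflow}
a_{t+1}=a_t+\nabla_2d_t,\qquad T_1b_{t+1}=b_t+\nabla_2d_t .
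\end{equation}
Replacing $d$ by $\alpha a+\beta b$ gives the linearized flow $q\mapsto Uq$. We let $\Phi(s)=e^s-1-s$ and set
$$
\|q\|_2^2=\sum_x\alpha a^2+\beta b^2,\qquad E(q)=\sum_x\alpha\Phi(a)+\beta\Phi(b).
$$
The energy $E(q)$ is finite exactly when $q\in\ell^2$, and a bound for either of $E(q)$, $\|q\|_2$ gives a bound for the other. The map $q_t\mapsto q_{t+1}$ is a homeomorphism of $\ell^2$. It preserves finiteness of the support, and it preserves $E$ because
$$
\alpha\Phi(a_{t+1})+\beta\Phi(T_1b_{t+1})=\alpha\Phi(a_t)+\beta\Phi(b_t)+\nabla_2\Phi(d_t).
$$

Next we define the transform. For $k=k_1+ik_2$ in the upper half-plane $\UH$, let
$$
\zeta=\frac{k+\alpha}{k-\beta},\qquad \psi_0(x,k)=\zeta^{x_1}k^{x_2},\qquad
\omega=\frac{\bar k-\beta}{k-\beta},\qquad c=\frac1{2\pi i\,\bar k(\bar k+\alpha)}.
$$
We put $e_k(x)=\psi_0/\bar\psi_0=e^{ix\cdot\theta}$, where $\theta=\theta(k)=(2\arg\zeta,2\arg k)$. The Lax operator is $K=(T_2+A)-T_1(T_2-B)$, and we write
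$$
L=\psi_0^{-1}K\psi_0=P+V,\qquad P=(kT_2+\alpha)-\zeta T_1(kT_2-\beta).
$$
We use $\hat u(\xi)=\sum u(x)e^{-ix\cdot\xi}$ and $\langle u,v\rangle=\sum uv$, and $|\xi|$ denotes the distance to $0$ on the torus. Let $p(\xi)$ be the symbol of $P$, and let $G$ denote both the multiplier with symbol $1/p$ and its kernel. For finitely supported $q$, the Jost solution and the scattering data are
\begin{equation}\label{jost}
\chi=(I+GV)^{-1}1,\qquad S(q)(k)=c\,\langle e_k,V\chi\rangle .
\end{equation}
The linearization of $V1$ at $q=0$ is $f=\alpha a+\beta\zeta T_1b$, and that of $S$ is
$$
\Lambda q=c\,\hat f(-\theta(k)).
$$
We will see that $\Lambda$ is a real-linear isometry of $\ell^2$ onto $\cH=L^2(\UH;8k_2\,dk)$, where $dk$ is area, and that $\Lambda U=\omega\Lambda$. The phase of $S$ is not continuous on $\ell^2$, so we renormalize:
$$
\cR(q)=e^{-2i\im\lambda(q)}S(q),\qquad \lambda(q)=-(Gf)(0).
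$$

Our first theorem gives the properties of this transform.

\begin{theorem}\label{thmA}
For every $q\in\ell^2$ and every $k\in\UH$, the operator $I+GV$ is invertible on $\ell^4$. The map $\cR$ extends to a continuous map from $\ell^2$ to $\cH$, and
$$
\|\cR(q)\|_{\cH}^2=2E(q).
$$
\end{theorem}

Given a solution $q_t$ in $\ell^2$, we define for $t\neq0$ and almost every $k$
\begin{equation}\label{phase}
\varphi_t(k)=\frac1{2\pi^2}\im\int\frac{1_{\{|\xi|<1/|t|\}}\hat f_t(\xi)-\hat f_0(\xi)}{p(\xi)}\,d\xi .
\end{equation}
The following is our main result.

\begin{theorem}\label{thmB}
Let $q_t$ solve (\ref{logflow}) with $q_0\in\ell^2$.

a) As $t\to\pm\infty$ we have $\|q_t\|_\infty\to0$ and
$$
\big\|q_t-U^t\Lambda^{-1}\big(e^{i\varphi_t}\cR(q_0)\big)\big\|_2\to0 .
$$
Moreover $\varphi_{t'}-\varphi_t\to0$ locally uniformly in $\UH$, uniformly for $1\le t'/t\le2$.

b) If $q_0\in\ell^1$, there is $q_\infty\in\ell^2$ such that $\|q_t-U^tq_\infty\|_2\to0$ both as $t\to\infty$ and as $t\to-\infty$. If $q_0$ has finite support, then $\Lambda q_\infty=S(q_0)$.

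c) The set of $q_0$ for which $U^{-t}q_t$ converges in $\ell^2$ as $t\to\infty$ is meager in $\ell^2$.
\end{theorem}

The proofs start from the fact that $\det(I+GV)$ is a Laplace transform for a dimer model. Hence it is positive and its logarithm is convex in $q$. On the other hand, the Laplacian in $k$ of this logarithm is $-4|S|^2$. Together these facts exclude exceptional points, give the Plancherel identity, and control the low frequencies of $q_t$ uniformly in time. We then expand $S$ into an oscillatory sum and a remainder which is small at large times. The inverse problem is never used, and we make no claim about the injectivity or the range of $\cR$.

Several ingredients come from earlier work. The dimer measures are those of Kenyon, Okounkov and Sheffield \cite{KOS}, and Dub\'edat \cite{Du} studies their Laplace transforms as determinants. Formula (\ref{lap}) is a relative of the $\tau$-function formula for the Davey--Stewartson density and of the $\bar\partial$ equation for the determinant in \cite{Pe2}. Lemmas \ref{mult} and \ref{hlem} are lattice versions of estimates in \cite{NRT}. We prove them by bounding multilinear expressions by positive forms in the Fourier variables, as in Brown, Ott and Perry \cite{BOP}.

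Section \ref{sdet} treats the determinant and section \ref{slow} the low frequencies. In section \ref{sjost} we construct Jost solutions for data in $\ell^2$. Theorem \ref{thmA} is proved in section \ref{sexp} and Theorem \ref{thmB} in section \ref{stime}. Two standard oscillatory estimates are in the appendix. Constants may depend on $\alpha$, $\beta$, a bound for $\|q\|_2$ and, from section \ref{sjost} on, a compact subset of $\UH$ containing $k$.

\section{The determinant}\label{sdet}

We first locate the zeros of $p$. If $p(\xi)=0$, then $\zeta(ke^{i\xi_2})=\zeta(k)e^{i\xi_1}$. On a circle centered at $0$, $|\zeta(z)|$ is a strictly increasing function of $\re z$. Thus $ke^{i\xi_2}$ is $k$ or $\bar k$, and the zeros are $0$ and $-\theta$. We have $p(\xi-\theta)=\overline{p(-\xi)}$ and
\begin{equation}\label{plin}
p(\xi)=-i\Big((k+\alpha)\xi_1+\frac{k}{k-\beta}\xi_2\Big)+O(|\xi|^2),\qquad \im\frac{(k+\alpha)(k-\beta)}k>0 .
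\end{equation}
So $|p|$ is comparable to the distance to $\{0,-\theta\}$, locally uniformly in $k$. In particular the kernel $G$ lies in $\ell^4$, and $P$ is injective on $\ell^4$.

Put $\cG=\psi_0G$. Evaluating the $\xi_1$ integral by residues gives a formula of a familiar type (see \cite{BCT}),
\begin{equation}\label{contour}
\cG(x,k)=\frac1{2\pi i}\int_{\bar k}^k\psi_0(x,z)\frac{dz}{z(z+\alpha)} .
\end{equation}
The path is the arc of $|z|=|k|$ through $-|k|$ if $x_1\ge1$, and the arc through $|k|$ if $x_1\le0$. In both cases the integrand is holomorphic near the path, and $|\psi_0(x,z)|\le|\psi_0(x,k)|$ on it. Hence $\cG$ is real and, with $\bar\partial=\partial/\partial\bar k$,
\begin{equation}\label{dG}
\bar\partial\cG=-c\,\bar\psi_0,\qquad |G(x)|\le C/|k|\quad\text{for }|k|\ge2 .
\end{equation}

It is useful to enlarge the class of operators. Take a white and a black copy of $\Z^2$, and join the white vertex $x$ to the black vertices $x+j$, $j\in\{0,1\}^2$. The result is a square lattice. For a real function $w$ on its edges, let
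$$
K_w\psi(x)=\sum_j\kappa_je^{w_j(x)}\psi(x+j),\qquad(\kappa_{00},\kappa_{01},\kappa_{11},\kappa_{10})=(\alpha,1,-1,\beta),
$$
and $L_w=\psi_0^{-1}K_w\psi_0=P+V_w$. The operator $K$ corresponds to $w_{00}=a$, $w_{10}=T_1b$, $w_{01}=w_{11}=0$. Each face has exactly one negative coefficient, so these are Kasteleyn operators.

We use the following result \cite[Section 4]{KOS}, for the periodic edge weights $|\kappa_j\psi_0(j,k)|$. There is a probability measure on perfect matchings under which distinct edges $(x^m,x^m+j^m)$, $m=1,\dots,n$, all occur with probability
$$
\det\big[\kappa_{j^m}\cG(x^m+j^m-x^{m'},k)\big]_{m,m'=1}^n .
$$
Let $\Ex_k$ be the expectation, $1_\ed$ the indicator that the edge $\ed$ occurs, and $\rho_\ed=\Ex_k1_\ed$. For finitely supported $w$, expanding $\prod(1+(e^{w_\ed}-1)1_\ed)$ gives
\begin{equation}\label{Z}
Z(w):=\det(I+GV_w)=\Ex_k\exp\sum_\ed w_\ed1_\ed>0 .
\end{equation}
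By (\ref{contour}), $\rho_\ed$ is the harmonic measure in $\UH$ of $(-\alpha,0)$ for edges of type $00$, and of $(0,\beta)$ for edges of type $10$.

In the rest of this section, $q$ has finite support and $w$ is the corresponding function on edges. By (\ref{Z}), $\chi$ is well defined, and it is the only solution of $L\chi=0$ in $1+\ell^4$. We put
$$
X=\sum_\ed w_\ed(1_\ed-\rho_\ed),\qquad F_q(k)=\log\Ex_ke^X\ge0,\qquad \Psi_r(q)=\int_\R F_q(k_1+ir)\,dk_1 .
$$

\begin{proposition}\label{finite}
For finitely supported $q$ and $r>0$ we have
\begin{gather}
\bar\partial\chi=S\,\bar e_k\,\bar\chi,\label{dbar}\\
\Psi_r(q)=4\int_\UH\min(r,k_2)|S|^2\,dk,\label{Psi}\\
\Var_kX=\frac4\pi\int_\UH\log\Big|\frac{k-\bar k'}{k-k'}\Big|\,|\Lambda q(k')|^2\,dk'.\label{var}
\end{gather}
Furthermore, $\|S(q)\|_\cH^2=2E(q)$ and $\|\Lambda q\|_\cH=\|q\|_2$.
\end{proposition}

\begin{proof}
Let $W=K_w-K_0$ and $Y=W(I+\cG W)^{-1}$, where $\cG$ acts by convolution. These are finite real matrices. With $\psi=\psi_0\chi=(I+\cG W)^{-1}\psi_0$, we have $S=c\langle1/\bar\psi_0,Y\psi_0\rangle$. By (\ref{dG}), $\bar\partial\cG$ is the rank one operator $-c\,\bar\psi_0\langle1/\bar\psi_0,\cdot\rangle$. Hence
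$$
\bar\partial\psi=-(I+\cG W)^{-1}(\bar\partial\cG)W\psi=S\bar\psi,
$$
which is (\ref{dbar}). Since $\cG$ and the $\rho_\ed$ are harmonic in $k$,
\begin{equation}\label{lap}
\bar\partial\partial F_q=\bar\partial\operatorname{tr}(Y\partial\cG)=-\operatorname{tr}(Y\,\bar\partial\cG\,Y\,\partial\cG)=-|S|^2 .
\end{equation}
Also $|X|\le\|w\|_1$, so
\begin{equation}\label{Fbound}
0\le F_q\le\Ex_k\Phi(X)\le C(\|w\|_1)\sum_\ed|w_\ed|\rho_\ed(1-\rho_\ed).
\end{equation}
Thus $F_q$ is a bounded superharmonic function which tends to $0$ at every real point other than $-\alpha,0,\beta$. Its greatest harmonic minorant vanishes, and the Riesz decomposition gives
\begin{equation}\label{riesz}
F_q(k)=\frac2\pi\int_\UH\log\Big|\frac{k-\bar k'}{k-k'}\Big|\,|S(k')|^2\,dk'.
\end{equation}
The integral of the logarithm over the line $k_2=r$ is $2\pi\min(r,k_2')$, which gives (\ref{Psi}).

By (\ref{dG}), $Z=1+\sum(e^{w_\ed}-1)\rho_\ed+O(|k|^{-2})$ for large $k$, and so $F_q=\sum\Phi(w_\ed)\rho_\ed+O(|k|^{-2})$. The integral of $\rho_\ed$ over a horizontal line is $\alpha$ or $\beta$, according to the type of $\ed$. Therefore $\Psi_r(q)\to E(q)$ as $r\to\infty$, and (\ref{Psi}) gives $\|S\|_\cH^2=2E$.

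Finally, $\frac12\Var_kX$ is the coefficient of $\epsilon^2$ in $F_{\epsilon q}$, so it satisfies (\ref{lap}) with $\Lambda q$ in place of $S$. It is bounded, vanishes at the same boundary points, and equals $\frac12\sum w_\ed^2\rho_\ed+O(|k|^{-2})$. The same argument gives (\ref{var}) and $\|\Lambda q\|_\cH=\|q\|_2$.
\end{proof}

\begin{lemma}\label{evol}
If $q_0$ has finite support, then $S(q_t(\cdot+z))=\omega^t\bar e_k(z)S(q_0)$ for $t\in\Z$ and $z\in\Z^2$. Also $\Lambda U=\omega\Lambda$.
\end{lemma}

\begin{proof}
Let $K^t$ be the Lax operator at time $t$ and let $B'$ be the function $T_1B_{t+1}$. By (\ref{flow}), $(T_2+A_{t+1})(T_2-B_t)=(T_2-B')(T_2+A_t)$, and hence $K^{t+1}(T_2-B_t)=(T_2-B')K^t$. Uniqueness of the Jost solution gives $\chi_{t+1}=(kT_2-B_t)\chi_t/(k-\beta)$. Applying $\bar\partial$ and using (\ref{dbar}), we find $S(q_{t+1})=\omega S(q_t)$. Linearizing gives the last claim. Translating $q$ translates $\chi$, which by (\ref{dbar}) produces the factor $\bar e_k(z)$.
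\end{proof}

\begin{lemma}\label{lip}
For finitely supported $q,q'$ in a ball of $\ell^2$ and all $r>0$,
$$
\int_\R|F_q-F_{q'}|(k_1+ir)\,dk_1\le C\|q-q'\|_2 ,
$$
with $C$ independent of $r$.
\end{lemma}

\begin{proof}
For measurable $I\subset\R$, the function $q\mapsto\int_IF_q(k_1+ir)\,dk_1$ is convex and lies between $0$ and $E(q)$. It is therefore Lipschitz on balls, uniformly in $I$ and $r$. Apply this to the set where $F_q>F_{q'}$ and to its complement.
\end{proof}

It follows that $\Psi_r$ extends continuously to $\ell^2$, increases with $r$, and is conserved by the flow. Uniformly on compact subsets of $\ell^2$,
\begin{equation}\label{Psilim}
\lim_{r\to0}\Psi_r(q)=0,\qquad\lim_{r\to\infty}\Psi_r(q)=E(q).
\end{equation}

\section{Low frequencies}\label{slow}

In this section we show that the conserved quantity $\Psi_r$ controls the ordinary Fourier transform of $q$ near the origin.

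The level sets of $\arg k$ in $\UH$ are rays from $0$, and those of $\arg\zeta$ are circular arcs from $-\alpha$ to $\beta$. Each ray meets each arc once. Thus $\theta$ maps $\UH$ bijectively onto the set of points of the torus with both coordinates non-zero. Its Jacobian is
$$
J(k)=\frac{4k_2(|k|^2+\alpha\beta)}{|k(k+\alpha)(k-\beta)|^2}>0 .
$$
The map $\Lambda$ extends to an isometry on $\ell^2$. Applying it to the Fourier projections of $q$ onto symmetric sets, we obtain for almost every $\xi$
\begin{equation}\label{ptwise}
\alpha|\hat a(\xi)|^2+\beta|\hat b(\xi)|^2=16\pi^2\sum_{\theta(k)=\pm\xi}\frac{k_2|\Lambda q(k)|^2}{J(k)} .
\end{equation}
The real-linear map which takes $\hat q(\xi)\in\mathbf C^2$ to these two values of $\Lambda q$ is thus injective, and hence bijective. This shows that $\Lambda$ maps onto $\cH$.

\begin{proposition}\label{low}
For $q\in\ell^2$ and $0<r\le1$,
$$
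\frac1r\int_{|\xi|<r}|\hat q|\,d\xi\le C\,\Psi_r(q)^{1/42}.
$$
\end{proposition}

\begin{proof}
By continuity we may take $q$ finitely supported. Let $\Omega=\{k:|\theta(k)|<r\}$. By (\ref{ptwise}), the left side is at most $Cr^{-1}\int_\Omega(k_2J)^{1/2}|\Lambda q|\,dk$. On $\Omega$ we have
$$
|\sin\arg k|=\frac{k_2}{|k|}\le r,\qquad|\sin\arg\zeta|=\frac{k_2}{|k+\alpha||k-\beta|}\le r .
$$
For large $M$, let $\Omega_M$ be the part of $\Omega$ where $|k|\le M$ and the distance to $\{-\alpha,0,\beta\}$ is at least $1/M$. On $\Omega\setminus\Omega_M$ one of the two sines is $O(r/M)$. So the integral of $J$ over this set is $O(r^2/M)$, and by the Cauchy--Schwarz inequality the set contributes at most $CM^{-1/2}$.

On $\Omega_M$ we have $k_2\le y:=Mr$ and $(k_2J)^{1/2}\le CMk_2$. On the box $|k_1-s|<y$, $k_2\le y$, the logarithm in (\ref{var}) with pole $s+iy$ is at least $k_2/(Cy)$. So the integral of $k_2|\Lambda q|$ over the box is at most $Cy^2(\Var_{s+iy}X)^{1/2}$. Integrating in $s$, we see that $\Omega_M$ contributes at most
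\begin{equation}\label{contrib}
CM^2\int_{-2M}^{2M}(\Var_{s+iy}X)^{1/2}\,ds .
\end{equation}

We estimate the variance by interpolating between the first and fourth moments. Since $\Ex X=0$, we have $\Ex\Phi(X)=e^{F_q}-1$ and $\Ex|X|=2\Ex X_+\le2\log(1+e^{F_q})$. Using the first when $F_q\le1$ and the second otherwise, we get $\Ex|X|\le C(F_q^{1/2}+F_q)$. The probability that $|X|>s+F_q+F_{-q}$ is at most $2e^{-s}$, so $(\Ex X^4)^{1/4}\le C(1+F_q+F_{-q})$. Hence
$$
(\Var X)^{1/2}\le C(F_q^{1/2}+F_q)^{1/3}(1+F_q+F_{-q})^{2/3}.
$$
By (\ref{Psi}), $\Psi_y(\pm q)\le E(\pm q)$ and $\Psi_y(q)\le M\Psi_r(q)$. H\"older's inequality now bounds (\ref{contrib}) by $CM^3\Psi_r^{1/6}$. If $\Psi_r$ is small we choose $M=\Psi_r^{-1/21}$. Otherwise the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

For a solution $q_t$ in $\ell^2$, we conclude that
\begin{equation}\label{mu}
\mu(r):=\sup_t\sup_{r'\le r}\frac1{r'}\int_{|\xi|<r'}|\hat q_t|\,d\xi\le C\,\Psi_r(q_0)^{1/42}\to0\qquad\text{as }r\to0 .
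\end{equation}

\section{Constructing the Jost solutions}\label{sjost}

Let $\cX$ and $\cX^*$ be the spaces with squared norms $\int|p||\hat u|^2$ and $\int|p|^{-1}|\hat u|^2$. Then $P$ is an isometry of $\cX$ onto $\cX^*$. Since $|p|^{-1/2}\in L^{4,\infty}$, the H\"older and Hausdorff--Young inequalities in Lorentz spaces give $\cX\subset\ell^4$ and, by duality, $\ell^{4/3}\subset\cX^*$. In particular $G$ maps $\ell^{4/3}$ to $\ell^4$.

We call a difference operator $L$ \emph{regular with constant $C$} if for each $y\in\ell^{4/3}$ the equation $Lu=y$ has exactly one solution in $\ell^4$, and $\|u\|_4\le C\|y\|_{4/3}$. If $L=P+V$ and the coefficients of $V$ are in $\ell^2$, regularity is equivalent to the invertibility of $I+GV$ on $\ell^4$, and it passes to the transpose $L^\top$. We will measure concentration at the two critical frequencies by
$$
\nu_\eta(v)=\sup_{r\le\eta}\frac1r\int_{|\xi|<r}\big(|\hat v(\xi)|+|\hat v(\xi+\theta)|\big)\,d\xi\le C\|v\|_2 .
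$$

\begin{lemma}\label{mult}
If $v\in\ell^2$ is real and $\eta$ is small, then multiplication by $v$ maps $\cX$ to $\cX^*$ with norm at most $C(\nu_\eta(v)\|v\|_2)^{1/2}+C\eta^{-1/2}\|v\|_4$.
\end{lemma}

\begin{proof}
We estimate $\sum vu\bar u'$ for $u,u'\in\cX$. The part of $u$ with frequencies at distance at least $\eta/4$ from $\{0,-\theta\}$ has $\ell^2$ norm at most $C\eta^{-1/2}\|u\|_\cX$, and similarly for $u'$. By H\"older's inequality these parts give the second term.

Decompose what remains into dyadic annuli about the two zeros of $p$, and consider annuli of radii $2^{-i}\ge2^{-j}$. The difference of the two frequencies lies within $C2^{-i}$ of $0$ or $\pm\theta$, and $|\hat v|$ is even. So the form $\iint|\hat v(\xi-\xi')||\hat u(\xi')||\hat u'(\xi)|$ on this pair of annuli has norm at most $C\min(2^{-i}\nu_\eta(v),2^{-j}\|v\|_2)$ on $L^2\times L^2$. On $\cX\times\cX$ the bound becomes $C\min(2^{(j-i)/2}\nu_\eta(v),2^{-(j-i)/2}\|v\|_2)$. Summing in $j-i$ gives the first term.
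\end{proof}

\begin{proposition}\label{reg}
Let $k^n\to k^0\in\UH$ and let $w^n$ be bounded in $\ell^2$. Suppose that $\lim_{\eta\to0}\limsup_n\nu_\eta(w^n)=0$, where $\nu_\eta$ is formed with $\theta(k^n)$. Then for large $n$ the operators $L_{w^n}$ at $k^n$ are regular with a common constant.
\end{proposition}

\begin{proof}
It is enough to show that every subsequence has a further subsequence with this property. Thus we may assume that the decreasing rearrangements of $|w^n|$ converge termwise. The limit lies in $\ell^2$. Given $\epsilon>0$, we can therefore find $n_0$ and write $w^n=w_I+w_{II}+w_{III}$ with disjoint supports, where $w_I$ is supported on at most $n_0$ edges, $\|w_{II}\|_2\le\epsilon$, and $\|w_{III}\|_\infty\to0$. Put $w'=w_{II}+w_{III}$.

The operator $V_{w_{II}}:\cX\to\cX^*$ has norm $O(\epsilon)$. The function $v=e^{w_{III}}-1$ differs from $w^n-w_{II}$ by a sequence with $\ell^1$ norm at most $C(n_0)$. Hence
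$$
\nu_\eta(v)\le\nu_\eta(w^n)+C\epsilon+C(n_0)\eta,\qquad\|v\|_4\to0 .
$$
We choose $\epsilon$ small, then $\eta$ small, then $n$ large. By Lemma \ref{mult}, $V_{w'}:\cX\to\cX^*$ has norm at most $1/2$. An $\ell^4$ solution of $L_{w'}u=0$ has $Pu\in\ell^{4/3}$, and so lies in $\cX$. It follows that $L_{w'}$ is regular with a uniform constant.

We claim that
\begin{equation}\label{detlow}
\det(I+L_{w'}^{-1}V_{w_I})\ge e^{-\|w_I\|_1}.
\end{equation}
If $w'$ has finite support, the determinant equals $Z(w'+w_I)/Z(w')$ and the claim follows from (\ref{Z}). In general we truncate $w'$ to large finite sets. The inverses converge in norm, so (\ref{detlow}) persists. This is the determinant of a matrix of size at most $n_0$ with bounded entries. By Cramer's rule, $I+L_{w'}^{-1}V_{w_I}$ has a uniformly bounded inverse on $\ell^4$. Since $L_{w^n}=L_{w'}+V_{w_I}$, the proof is complete.
\end{proof}

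For $q\in\ell^2$ we cannot ask that a solution tend to $1$ at infinity. The obstruction comes from the zero of $p$ at the origin, and we remove it by a gauge transformation.

Given $k^0\in\UH$, let $\theta^0=\theta(k^0)$. Let $\Pi$ be a multiplier whose symbol is smooth, is supported in $|\xi+\theta^0|<|\theta^0|/10$, and equals $1$ for $|\xi+\theta^0|<|\theta^0|/20$. From now on $\Delta$ is a disc centered at $k^0$, so small that the closure of $3\Delta$ lies in $\UH$ and $|\theta-\theta^0|<|\theta^0|/40$ there. With $\tilde f=\alpha a+\beta\zeta b$, the linearization of $V^\top1$, we set
\begin{align*}
g&=-G(1-\Pi)f,& h&=-G\Pi f,\\
\tilde g&=-G^\top(1-\Pi^\top)\tilde f,&\tilde h&=-G^\top\Pi^\top\tilde f .
\end{align*}
For $q\in\ell^2$, $g$ is only defined up to a constant, and we put $g^\circ=g-g(0)$. Since $p(\xi)+p(-\xi)=O(|\xi|^2)$, the functions $\nabla g$ and $\gamma=g+\tilde g$ are obtained from $q$ by Mikhlin multipliers which are holomorphic in $k\in3\Delta$. Let
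$$
N(x)=\sum_{|x'-x|\le2}\Big(|q(x')|+\int_{3\Delta}(|\Pi f|+|\nabla g|+|\gamma|)(x')\,dk\Big).
$$
Then $\|N\|_2\le C\|q\|_2$ and $\|N\|_4\le C\|q\|_4$. We write $\|\cdot\|_*$ for the norm in $C^{10}(2\Delta)$, and $O(N^j)$ for a function of $(x,k)$ whose $\|\cdot\|_*$ norm at $x$ is at most $CN(x)^j$. By Cauchy's estimates, $\Pi f$, $\nabla g$ and $\gamma$ are $O(N)$.

\begin{lemma}\label{hlem}
Let $\varepsilon(k)=\|q\|_4+\|h\|_4+\|\tilde h\|_4$. Then for small $\eta>0$,
$$
\|\varepsilon\|_{L^4(\Delta)}\le C\|q\|_2,\qquad\|\varepsilon\|_{L^2(\Delta)}\le C_\eta\|q\|_4+C\eta^{1/2}\|q\|_2 .
$$
\end{lemma}

\begin{proof}
By the Hausdorff--Young inequality,
$$
\|h\|_4^{4/3}\le C\int|\hat q(\xi)|^{4/3}|\xi+\theta(k)|^{-4/3}\,d\xi .
$$
Convolution with $|\xi|^{-4/3}$ maps $L^{3/2}$ to $L^3$, and $\theta$ is a diffeomorphism. This gives the first estimate. For the second, split the symbol of $G\Pi$ smoothly at $|\xi+\theta|=\eta$. The outer part is bounded on $\ell^4$ with norm $C_\eta$. For the inner part the kernel above has $L^1$ norm $O(\eta^{2/3})$, and we use Young's inequality in $L^{3/2}$. The same proof applies to $\tilde h$.
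\end{proof}

Let $L_g=e^{-g}Le^g=P+V_g$ and $\tilde L=e^{-\tilde g}L^\top e^{\tilde g}=P^\top+\tilde V$. The coefficients of $V_g$ and $\tilde V$ are $O(N)$. Since $P1=0$, Taylor's formula gives $L_g1=Pg+f+O(N^2)$, and similarly for $\tilde L$. Thus
\begin{equation}\label{Lg}
L_g1=\Pi f+Q,\qquad\tilde L1=\Pi^\top\tilde f+\tilde Q,\qquad Q,\tilde Q=O(N^2).
\end{equation}
We have $L_g=e^{-i\im g}L_we^{i\im g}$, where $w$ is obtained by adding $\re(g(x+j)-g(x))$ to the edge function of $q$. This $w$ satisfies
\begin{equation}\label{what}
|\hat w(\xi)|\le C|\hat q(\xi)| .
\end{equation}
Also $\tilde L=e^{-\gamma}L_g^\top e^\gamma$. If $q$ ranges over a compact subset of $\ell^2$, then $|\hat q|^2$ is uniformly integrable. By (\ref{what}) and Proposition \ref{reg}, $L_g$ and $\tilde L$ are regular with a constant which is uniform for such $q$ and $k\in\Delta$.

For almost every $k\in\Delta$ we may now define
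$$
s=-L_g^{-1}(Q+V_gh),\qquad\tilde s=-\tilde L^{-1}(\tilde Q+\tilde V\tilde h),\qquad u=e^{g^\circ}(1+h+s).
$$
Since $\|N^2\|_{4/3}\le\|N\|_2\|N\|_4$, we have
\begin{equation}\label{sbound}
\|s\|_4+\|\tilde s\|_4+\|P^\top\tilde s\|_{4/3}\le C\varepsilon(k),
\end{equation}
where $C$ also depends on the regularity constant. By (\ref{Lg}) and $Ph=-\Pi f$, the function $u$ solves $Lu=0$. It is the only solution in $e^{g^\circ}(1+\ell^4)$.

If $q$ has finite support, then $g\in\ell^4$ and so $u=e^{-g(0)}\chi$. As $g(0)$ is holomorphic and $\lambda(q)=g(0)+h(0)$, equation (\ref{dbar}) becomes
\begin{equation}\label{dbaru}
\bar\partial u=\sigma\,\bar e_k\,\bar u,\qquad\sigma(q):=e^{-2i\im g(0)}S(q)=e^{2i\im h(0)}\cR(q).
\end{equation}

\section{Expanding the scattering data}\label{sexp}

\begin{proposition}\label{expand}
The map $\sigma$ extends continuously from $\ell^2$ to $L^2(\Delta)$, and $\bar\partial u=\sigma\bar e_k\bar u$ holds for all $q\in\ell^2$. We have
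\begin{equation}\label{expn}
\sigma(q)=c\sum_xe_k\,e^{2i\im g^\circ}(\Pi f+Q')+c\,\cE,\qquad Q'=O(N^2),\quad|\cE|\le C\varepsilon^2 .
\end{equation}
The sum converges in $L^2(\Delta)$. The constants depend only on $\Delta$, a bound for $\|q\|_2$, and the regularity constant of $L_g$ on $\Delta$.
\end{proposition}

\begin{proof}
We use Green's identity $\langle v',Lv\rangle=\langle L^\top v',v\rangle$ for $v,v'\in\ell^4$ with $Lv,L^\top v'\in\ell^{4/3}$, and the same identity for $P$. To prove it, insert a cutoff at scale $R$. The commutator contributes at most $CR^{-1}\sum_{|x|\sim R}(|v|^2+|v'|^2)$, which tends to $0$ by H\"older's inequality.

Suppose first that $q$ has finite support. Because $K$ is real, $L^\top(e_k\bar v)=e_k\overline{L^\top v}$, and the same holds for $P$. Hence
$$
\tilde\chi=e_k\,\overline{e^{\tilde g}(1+\tilde h+\tilde s)}
$$
satisfies $L^\top\tilde\chi=0$ and $\tilde\chi-e_k\in\ell^4$. The function $Le^g=e^g(\Pi f+Q)$ is in $\ell^1$. Since $L^\top(\tilde\chi-e_k)=-V^\top e_k$, Green's identity gives
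$$
\langle\tilde\chi,Le^g\rangle=\langle e_k,Le^g\rangle+\langle\tilde\chi-e_k,L(e^g-\chi)\rangle=\langle e_k,Pe^g\rangle+\langle e_k,V\chi\rangle .
$$
The first term on the right is the value at $-\theta$ of the continuous function $\widehat{Pe^g}$. Since $\nabla e^g\in\ell^2$, the quotient $\widehat{Pe^g}/p$ is square integrable near $-\theta$. As $1/p$ is not, this value is zero. With $\Theta=e^{2i\im g^\circ+\bar\gamma}$, we obtain
$$
\sigma=c\sum_xe_k\,\Theta\,\overline{(1+\tilde h+\tilde s)}\,(\Pi f+Q).
$$
Here $\Theta$ is bounded and $|\nabla\Theta|\le CN$. The terms without $\tilde h$ or $\tilde s$ give the sum in (\ref{expn}), with $Q'=(e^{\bar\gamma}-1)\Pi f+e^{\bar\gamma}Q$.

Two of the other terms need a summation by parts. The Fourier transform of $\Upsilon=e_k\overline{\tilde h}\,\Pi f$ is supported within $|\theta^0|/4$ of $-\theta^0$. So $\Upsilon=\sum_j\nabla_j\Xi_j\Upsilon$ for fixed multipliers $\Xi_1,\Xi_2$ with smooth symbols. In the term containing $\tilde s$ and $\Pi f$, we use $\Pi f=-Ph$. This gives
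\begin{equation}\label{E}
\cE=\big\langle e_k\Theta\,\overline{(\tilde h+\tilde s)},Q\big\rangle+\sum_j\big\langle\nabla_j^\top\Theta,\Xi_j\Upsilon\big\rangle-\big\langle\Theta e_k\overline{P^\top\tilde s}+[P^\top,\Theta](e_k\overline{\tilde s}),\,h\big\rangle .
\end{equation}
In each pairing, one factor has $\ell^4$ norm $O(\varepsilon)$ and the other has $\ell^{4/3}$ norm $O(\varepsilon)$. This follows from (\ref{sbound}), the bounds for $N$, and $\ell^2\cdot\ell^4\subset\ell^{4/3}$. Thus $|\cE|\le C\varepsilon^2$.

For $q\in\ell^2$ we define $\sigma$ by (\ref{expn}) and (\ref{E}). Summing along a path gives $\|g(x)-g(x')\|_*\le C|x-x'|^{1/2}$, so Lemma \ref{bessel} applies to the sum in (\ref{expn}).

Let $q^n\to q$ in $\ell^2$. The amplitudes $\Pi f+Q'$ converge in $\ell^2(C^{10})$, and $g^\circ(x)$ converges in $C^{10}$ for each $x$. Approximating the limiting amplitude by one of finite support, we see from Lemma \ref{bessel} that the sums converge in $L^2(\Delta)$. By Lemma \ref{hlem} and linearity, $h$ and $\tilde h$ converge in $L^4(\Delta;\ell^4)$. The inverses of $L_g$ and $\tilde L$ converge uniformly in $k$. So $s$ and $\tilde s$ converge in $L^4(\Delta;\ell^4)$, and $P^\top\tilde s$ converges in $L^4(\Delta;\ell^{4/3})$. Finally, $\Theta$ converges boundedly and pointwise, and $\nabla\Theta/\Theta$ converges in $\ell^2$ uniformly in $k$. Hence $\cE$ converges in $L^2(\Delta)$, and $\sigma$ is continuous. Since $u(x)$ converges in $L^4(\Delta)$ for each $x$, the $\bar\partial$ equation passes to the limit.
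\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The first statement is Proposition \ref{reg} for a constant sequence. By (\ref{dbaru}), Lemma \ref{hlem} and Proposition \ref{expand}, $\cR$ extends continuously from $\ell^2$ to $L^2_{loc}(\UH)$.

Let $q^n\to q$, with $q^n$ finitely supported. We show that the measures $k_2|S(q^n)|^2\,dk$ are tight in $\UH$. By (\ref{Psi}), the mass of $\{k_2<r\}$ is at most $\Psi_r(q^n)/4$, and the mass of $\{k_2>2r\}$ is at most $(E(q^n)-\Psi_r(q^n))/2$. By (\ref{Psilim}), these are uniformly small for $r$ small and $r$ large, respectively. For fixed $r$, (\ref{riesz}) bounds the mass of $\{k_2\le2r,\ |k_1|>M\}$ by
$$
C\int_{|k_1|>M}F_{q^n}(k_1+ir)\,dk_1 .
$$
This is uniformly small for large $M$, since the integrands converge in $L^1(\R)$ by Lemma \ref{lip}.

Thus $\cR(q^n)\to\cR(q)$ in $\cH$, and the Plancherel identity follows from Proposition \ref{finite}. Since this holds for every approximating sequence of finite support, $\cR$ is continuous into $\cH$.
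\end{proof}

\section{Large times}\label{stime}

Fix a solution $q_t$ in $\ell^2$. A subscript $t$ marks the quantities formed from $q_t$. As $d_t-\alpha a_t-\beta b_t$ is bounded in $\ell^1$, (\ref{logflow}) gives
\begin{equation}\label{incr}
|\hat q_{t+1}(\xi)-\hat q_t(\xi)|\le C|\xi|\,(|\hat q_t(\xi)|+1).
\end{equation}
Thus the integral (\ref{phase}) converges near $\xi=0$. It converges near $-\theta$ for almost every $k$, by Fubini's theorem.

We work on a disc $\Delta$, with $|t|$ so large that the symbol of $\Pi$ vanishes for $|\xi|<1/|t|$. Put
$$
\lambda_t=-\frac1{4\pi^2}\int_{|\xi|<1/|t|}\frac{\hat f_t}p\,d\xi .
$$
The Fourier integrals for $\lambda_t$ and $g_t(x)$ may diverge at $\xi=0$. We will only use differences of two of them. By (\ref{logflow}) and (\ref{incr}), these converge and depend continuously on $q_0\in\ell^2$. Lemma \ref{evol} and Proposition \ref{expand} therefore give
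\begin{equation}\label{sigevol}
\sigma(q_t(\cdot+z))=\omega^t\,\bar e_k(z)\,e^{-2i\im(g_t(z)-g_0(0))}\sigma(q_0).
\end{equation}
We also have
\begin{equation}\label{flat}
\varphi_t=\varphi_t^\flat+2\im h_0(0),\qquad\varphi^\flat_t:=2\im(g_0(0)-\lambda_t).
\end{equation}

\begin{lemma}\label{phases}
For large $|t|$, $1\le t'/t\le2$ and $x\in\Z^2$,
\begin{gather}
\|\lambda_{t'}-\lambda_t\|_*\le C\mu(1/|t|)+C/|t|,\label{ph1}\\
\|g_0(0)-\lambda_t\|_*+\|g_t(x)-\lambda_t\|_*\le C\log(|x|+|t|).\label{ph2}
\end{gather}
For every fixed $C_0$,
\begin{equation}\label{ph3}
\lim_{|t|\to\infty}t^{-2}\sum_{|x|\le C_0|t|}\|g_t(x)-\lambda_t\|_*^2=0 .
\end{equation}
\end{lemma}

\begin{proof}
The symbol of $G(1-\Pi)$ and its $k$-derivatives are $O(1/|\xi|)$. In (\ref{ph1}), changing the domain of integration costs at most $C|t|\int_{|\xi|<1/|t|}|\hat q_t|$. By (\ref{incr}), each of the at most $|t|$ time steps costs at most $C\mu(1/|t|)/|t|+C/t^2$. This proves (\ref{ph1}), and summing over dyadic times bounds the first term of (\ref{ph2}). The second term is at most
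$$
C\int|\hat q_t(\xi)|\,\big|e^{ix\cdot\xi}-1_{\{|\xi|<1/|t|\}}\big|\frac{d\xi}{|\xi|}\le C\int|\hat q_t(\xi)|\min(|x|+|t|,1/|\xi|)\,d\xi,
$$
and we apply the Cauchy--Schwarz inequality.

If $|x|\le C_0|t|$, the same bound shows that the frequencies $|\xi|<M/|t|$ contribute at most $CM\mu(M/|t|)$ to $\|g_t(x)-\lambda_t\|_*$. By Plancherel's theorem and Cauchy's estimates, the other frequencies contribute a sequence with $\ell^2$ norm at most $C|t|/M$. We let $|t|\to\infty$, using (\ref{mu}), and then let $M\to\infty$.
\end{proof}

\begin{lemma}\label{good}
Any sequence $q^n=q_{t_n}(\cdot+z_n)$ has a subsequence with the following property. All but countably many $k^0\in\UH$ are centers of discs $\Delta$ on which the operators $L_g$ formed from $q^n$ are regular, with a constant independent of $k\in\Delta$ and of large $n$.
\end{lemma}

\begin{proof}
Choose the subsequence so that $|\hat q^n|^2d\xi$ converges weakly to a measure $m$. Suppose that $\theta^0=\theta(k^0)$ is not an atom of $m$. If $k^n\to k^0$, then by (\ref{what}) the corresponding edge functions satisfy
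$$
\limsup_n\nu_\eta(w^n)\le C\mu(\eta)+C\,m(\{|\xi-\theta^0|\le2\eta\})^{1/2}.
$$
This tends to $0$ with $\eta$. If there were no disc as claimed, we could choose a further subsequence and points $k^n\to k^0$ contradicting Proposition \ref{reg}.
\end{proof}

We call these discs \emph{good} for the subsequence.

\begin{proposition}\label{decay}
We have $\|q_t\|_\infty\to0$ as $|t|\to\infty$.
\end{proposition}

\begin{proof}
Otherwise there are $z_n$ and $|t_n|\to\infty$ such that $q^n=q_{t_n}(\cdot+z_n)$ converges weakly in $\ell^2$ to some $q^*\ne0$. Pass to a subsequence as in Lemma \ref{good}, and let $\Delta$ be a good disc. By (\ref{sigevol}), (\ref{ph2}) and Lemma \ref{stat}, $\sigma(q^n)$ tends weakly to $0$ in $L^2(\Delta)$.

Let $u^n$ be the solutions formed from $q^n$. For each $x$, $u^n(x)$ is bounded in $L^4(\Delta)$, by Lemma \ref{hlem} and (\ref{sbound}). Hence $\bar\partial u^n(x)=\sigma(q^n)\bar e_k\overline{u^n(x)}$ is bounded in $L^{4/3}(\Delta)$. By elliptic regularity and Rellich's theorem, we may assume that $u^n(x)\to u^*(x)$ in $L^2_{loc}(\Delta)$ and almost everywhere, for every $x$. Then $\bar\partial u^*(x)=0$.

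The function $u^*$ solves $Lu^*=0$ for the potential $q^*$. The functions $g^\circ$ formed from $q^n$ converge pointwise to the one formed from $q^*$. So Fatou's lemma gives $e^{-g^\circ}u^*-1\in\ell^4$ for almost every $k$. By uniqueness, $u^*$ is the solution $u$ formed from $q^*$. Proposition \ref{expand} now gives $\sigma(q^*)\overline{u^*(x)}=0$ for all $x$, and thus $\sigma(q^*)=0$ on $\Delta$.

The good discs cover almost all of $\UH$, so $\cR(q^*)=0$. By Theorem \ref{thmA}, $q^*=0$, which is a contradiction.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thmB}]
a) The decay is Proposition \ref{decay}, and the slow variation of $\varphi_t$ follows from (\ref{flat}), (\ref{ph1}) and (\ref{mu}). It remains to show that
\begin{equation}\label{goal}
\omega^{-t}e^{-i\varphi_t}\Lambda q_t\to\cR(q_0)\quad\text{in }\cH .
\end{equation}
Since $\|q_t\|_\infty\to0$, we have $\|\Lambda q_t\|_\cH^2=\|q_t\|_2^2\to2E(q_0)=\|\cR(q_0)\|_\cH^2$. So weak convergence is enough. By Lemma \ref{good}, we need only prove weak convergence in $L^2(\Delta)$ along a sequence of times for which $\Delta$ is good.

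By (\ref{sigevol}) and (\ref{flat}),
$$
\omega^te^{i\varphi_t}\cR(q_0)=e^{2i\im(g_t(0)-\lambda_t)}\sigma(q_t).
$$
We insert the expansion (\ref{expn}). As $\|q_t\|_4\to0$, the term with $Q'$ tends to $0$ in $L^2(\Delta)$ by Lemma \ref{bessel}, and $\cE$ tends to $0$ in $L^1(\Delta)$ by Lemma \ref{hlem}. Also $\Lambda q_t=c\sum_xe_k\Pi f_t$ on $\Delta$. With $\vartheta_t(x)=2\im(g_t(x)-\lambda_t)$, we obtain
\begin{equation}\label{diff}
\omega^te^{i\varphi_t}\cR(q_0)-\Lambda q_t=c\sum_xe_k\,(e^{i\vartheta_t}-1)\,\Pi f_t+o(1)\quad\text{in }L^1(\Delta).
\end{equation}

Multiply by $\omega^{-t}e^{-i\varphi^\flat_t}$ and by a test function, and integrate. Since $\Pi f_t=\alpha\Pi a_t+\beta\zeta T_1\Pi b_t$, the sum gives two terms, each at most $C\|q_t\|_2\|I_t\|_2$ with
$$
I_t(x)=\int e_k(x)\,\omega^{-t}e^{-i\varphi_t^\flat}(e^{i\vartheta_t(x)}-1)\,\Gamma\,dk
$$
for some fixed $\Gamma\in C_c^\infty(\Delta)$. Lemma \ref{stat} applies because of (\ref{ph2}). For $|x|>C_0|t|$ it gives $|I_t(x)|\le C|x|^{-2}$. For $|x|\le C_0|t|$ we write $e^{i\vartheta}-1=i\vartheta\int_0^1e^{iy\vartheta}dy$ and obtain $|I_t(x)|\le C\|\vartheta_t(x)\|_*/|t|$. By (\ref{ph3}), $\|I_t\|_2\to0$.

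Thus the left side of (\ref{diff}), multiplied by $\omega^{-t}e^{-i\varphi_t^\flat}$, tends to $0$ in distributions. It is bounded in $L^2(\Delta)$, so it tends to $0$ weakly. Since $\varphi_t-\varphi_t^\flat$ does not depend on $t$, (\ref{goal}) follows.

b) Applying (\ref{Fbound}) to truncations of $q_0\in\ell^1$ gives $\Psi_r(q_0)\le Cr\log(2/r)$ for $r\le1$. By (\ref{mu}), $\mu(r)\le Cr^{1/50}$, and hence $\int_{|\xi|<1/|t|}|\hat q_t|\,|\xi|^{-1}d\xi\to0$. So $\varphi_t\to2\im\lambda(q_0)$ as $t\to\pm\infty$. By part a) and dominated convergence, we may take $q_\infty=\Lambda^{-1}(e^{2i\im\lambda(q_0)}\cR(q_0))$.

c) We first show that small perturbations can change $\lambda$ substantially. Define real sequences $a^n\in\ell^1$ by
$$
\hat a^n(\xi)=\frac{i\xi_1}{|\xi|^2\,n\log2}\,\big(\phi(2^n\xi)-\phi(4^n\xi)\big),
$$
where $\phi$ is a smooth radial bump equal to $1$ near $0$. Then $\|a^n\|_2^2=O(1/n)$. By (\ref{plin}), for every $k\in\UH$,
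\begin{align*}
\lim_n\lambda((a^n,0))&=\frac\alpha{4\pi^2}\int_0^{2\pi}\frac{\cos y\,dy}{(k+\alpha)\cos y+k(k-\beta)^{-1}\sin y}\\
&=\frac\alpha{2\pi}\Big(k+\alpha+\frac{ik}{k-\beta}\Big)^{-1}.
\end{align*}
The imaginary part $v(k)$ of this limit is harmonic and not constant, so it is non-zero almost everywhere. Truncating, we find finitely supported $q^n\to0$ in $\ell^2$ with $\im\lambda(q^n)\to v$ pointwise. By the continuity of $\cR$, for every finitely supported $q$ and every $M\in\R$,
\begin{equation}\label{jump}
S(q+Mq^n)\to e^{2iMv}S(q)\quad\text{in }\cH .
\end{equation}

Suppose that the set in c) is not meager. Then for some $\delta>0$ its intersection with the open set $\{2E>\delta^2\}$ is not meager. It is covered by the closed sets
$$
\{q_0:\|U^{-t}q_t-U^{-T}q_T\|_2\le\delta/3\text{ for all }t\ge T\},\qquad T=1,2,\dots
$$
So one of these contains a ball lying in $\{2E>\delta^2\}$. Shrink the ball so that $U^{-T}q_T$ varies by at most $\delta/3$ on it. By part b), $\|S(q)-S(q')\|_\cH\le\delta$ for all finitely supported $q,q'$ in the ball. Fix such a $q$. By (\ref{jump}), $\|(e^{2iMv}-1)S(q)\|_\cH^2\le\delta^2$ for every $M$. The average of the left side over $0\le M\le M'$ tends to $2\|S(q)\|_\cH^2>2\delta^2$ as $M'\to\infty$. This is a contradiction.
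\end{proof}

\appendix
\section{Appendix: Oscillatory sums and integrals}

We keep the disc $\Delta$ and the norm $\|\cdot\|_*$ of section \ref{sjost}.

\begin{lemma}\label{bessel}
Let $\vartheta(x,k)$ be real, with $\|\vartheta(x)-\vartheta(x')\|_*\le C_1|x-x'|^{1/2}$. Then
$$
\Big\|\sum_xe_k(x)e^{i\vartheta(x)}\Gamma(x)\Big\|_{L^2(\Delta)}^2\le C(C_1)\sum_x\|\Gamma(x)\|_*^2 .
$$
\end{lemma}

\begin{proof}
Insert a non-negative cutoff supported in $2\Delta$ and equal to $1$ on $\Delta$, and expand the square. The term indexed by $x,x'$ has phase $(x-x')\cdot\theta(k)+\vartheta(x)-\vartheta(x')$. Since $J>0$, the gradient of this phase is at least $|x-x'|/C$ when $|x-x'|$ is large. Its derivatives up to order four are $O(|x-x'|)$. Three integrations by parts bound the term by $C(1+|x-x'|)^{-3}\|\Gamma(x)\|_*\|\Gamma(x')\|_*$. Schur's test completes the proof.
\end{proof}

\begin{lemma}\label{stat}
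Let $n=(x,t)\in\Z^3\setminus\{0\}$, let $\vartheta(k)$ be real with $\|\vartheta\|_*\le C_1\log(2+|n|)$, and let $\Gamma$ be supported in $\Delta$. Then
$$
\Big|\int e_k(x)\,\omega^{-t}e^{i\vartheta}\,\Gamma\,dk\Big|\le C(C_1)\,|n|^{-1}\|\Gamma\|_* .
$$
There is $C_0=C_0(\Delta)$ such that $|n|^{-1}$ may be replaced by $|n|^{-2}$ when $|x|>C_0|t|$.
\end{lemma}

\begin{proof}
We may assume that $|n|$ is large. We have $e_k(x)\omega^{-t}=e^{2i\im H_n}$, where
$$
H_n=x_1\log(k+\alpha)+x_2\log k+(t-x_1)\log(k-\beta).
$$
For real $n\ne0$, $k(k+\alpha)(k-\beta)H_n'$ is a non-zero real polynomial of degree at most two. Any zero it has in $\UH$ is therefore simple. By compactness, $|H_n'|+|H_n''|\ge|n|/C$ on $2\Delta$. The Hessian determinant of $\im H_n$ is $-|H_n''|^2$.

Thus the phases $(2\im H_n+\vartheta)/|n|$ are bounded in $C^{10}$, and at each point either the gradient or the Hessian determinant is bounded away from zero. A partition of unity and the method of stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Ho} give the first estimate. If $|x|>C_0|t|$, the gradient is bounded below everywhere because $J>0$, and we integrate by parts twice.
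\end{proof}

\end{document}
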